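# The sharp tail condition for the Poisson formula on groups with hyperbolic properties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaimanovich identified the Poisson boundary of groups with hyperbolic properties for measures μ with finite entropy and finite logarithmic moment. Chawla, Forghani, Frisch and Tiozzo showed that finite entropy suffices. We show that $\sum\mu(g)\log\log(e/\mu(g))<\infty$ suffices, and that a finite logarithmic moment alone also suffices. Both results follow from a series test for the tail of μ. We prove that this test is exactly sharp on every non-elementary hyperbolic group. The critical tail is $\log\log\log R/\log R$.

## 1. Introduction

Let μ be a probability measure on a countable group $G$, and let $x_n=h_1\cdots h_n$ be the random walk with independent increments of law μ. We consider four settings. Each has a length $|g|$ and a geometric boundary $B$.

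**(a)** $G$ is word hyperbolic, $|g|$ is a word length, and $B=\partial G$. The group generated by $\operatorname{supp}\mu$ is non-elementary.

**(b)** $G$ acts by isometries on a separable geodesic hyperbolic space $X$, $|g|=d(o,go)$, and $B=\partial X$. The semigroup generated by $\operatorname{supp}\mu$ is non-elementary and contains a loxodromic WPD element $f$. Here WPD means that for every $R$ there is $N$ such that only finitely many elements of $G$ move both $o$ and $f^No$ by at most $R$.

**(c)** $G$ is finitely generated with infinitely many ends, $|g|$ is a word length, and $B$ is the space of ends. The group generated by $\operatorname{supp}\mu$ preserves no nonempty finite set of ends.

**(d)** $G$ is a discrete subgroup of a connected semisimple Lie group with finite centre and no compact factors, $|g|=\operatorname{dist}(o,go)$ in the symmetric space, and $B$ is the Furstenberg boundary. The semigroup generated by $\operatorname{supp}\mu$ has Zariski dense image in the adjoint group.

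In each setting the walk has a limit $\xi\in B$, with no further condition on μ [K, MT1, GR]. Let λ be the law of ξ. The question is when $(B,\lambda)$ is the Poisson boundary.

### Previous results

- Kaimanovich [K, Theorems 7.7, 8.4, 10.7] proved that it is in (a), (c) and (d), if μ has finite entropy and finite logarithmic moment. Maher and Tiozzo [MT1, MT2] treated (b) under the same two hypotheses.
- Chawla, Forghani, Frisch and Tiozzo proved that finite entropy suffices for generating measures, first for hyperbolic groups and WPD actions [CFFT1], then for discrete subgroups of semisimple groups [CFFT2]. To my knowledge these are the best previous results in these settings.
- On free *semigroups*, Forghani and Tiozzo [FT] treated several classes of measures of infinite entropy. These include measures with finite logarithmic moment, a case they credit to Forghani and Kaimanovich. Their argument uses the absence of cancellation.
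- Chawla and Frisch [CF] constructed a measure on the free group $F_2$ for which $\partial F_2$ is not the Poisson boundary. So some hypothesis is necessary.

### New results

Call a non-increasing function $\varphi:\mathbb N\to[0,1]$ **light** if

$$\sum_{R\ge2}\frac{1}{R^{\,1+C\varphi(R)}\log R}=\infty\qquad\text{for every }C>0. \tag{1.1}$$

A function $\ell$ on $G$ has a **light tail** if $R\mapsto\mu\{g:\ell(g)>R\}$ is light. This holds if $\sum\mu(g)\log(1+\ell(g))<\infty$, and more generally if

$$\mu\{\ell>R\}=o\!\left(\frac{\log\log\log R}{\log R}\right).$$

No positive multiple of $\log\log\log R/\log R$ is light. These facts are checked in Section 3.

Define
$$\ell_\mu(g)=\inf_{k\ge0}\log\frac1{\mu^{*k}(g)}.$$
This variant of the Green metric (see [BHM]) is subadditive and is at most $\log(1/\mu(g))$.

**Theorem A.** *In each of the settings (a)–(d), $(B,\lambda)$ is the Poisson boundary if at least one of the functions $|g|$, $\log(1/\mu(g))$, $\ell_\mu(g)$ has a light tail. In particular, each of the following conditions suffices by itself:*

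$$\sum_g\mu(g)\log\log\frac{e}{\mu(g)}<\infty,\qquad\qquad\sum_g\mu(g)\log(1+|g|)<\infty. \tag{1.2}$$

The first condition weakens finite entropy by a whole logarithm. For an example, let $\sigma_n$ be uniform on the sphere of radius $n$ in $F_2$. Theorem A covers the measure proportional to $\sum_{n\ge2}\sigma_n/(n\log^2n)$, whose entropy and logarithmic moment are both infinite.

**Theorem B.** *Let $G$ be a non-elementary hyperbolic group, and let $\varphi:\mathbb N\to[0,1]$ be non-increasing and not light. There is a fully supported probability measure μ on $G$ such that*
$$\mu\{g:\ |g|>R\ \text{ or }\ \log(1/\mu(g))>R\}\le\varphi(R)\quad\text{for all large }R,$$
*and $(\partial G,\lambda)$ is not the Poisson boundary.*

Thus, on a non-elementary hyperbolic group, an eventual tail bound φ on either $|g|$ or $\log(1/\mu(g))$ forces $\partial G$ to be the Poisson boundary **if and only if** φ satisfies (1.1). This characterizes the sufficient tail bounds. It does not say that an individual measure with heavier tails must have a larger boundary.

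We also remove the entropy hypothesis from Kaimanovich's general strip criterion (Theorem 4.1).

Theorem A rests on two observations. First, the sufficiency half of the conditional entropy criterion needs no finiteness assumption. Second, $x_n$ usually lies at a scale where the harmonic measure of balls around ξ drops by half. Only $O(1+\ell_\mu(x_n))$ such scales are available, however large $|x_n|$ is.

## 2. Maximality without an entropy hypothesis

We work on $(G^{\mathbb Z},\mu^{\otimes\mathbb Z})$, with coordinates $h_i$, the ergodic shift θ, and $\mathcal F_n=\sigma(h_i:i\le n)$.

A *μ-boundary* is given by a random variable $\xi=\xi(h_1,h_2,\dots)$ with values in a measurable $G$-space, such that $\xi=h_1\cdot(\xi\circ\theta)$ almost surely. The Poisson boundary point ζ is such a variable, and every other one is a function of it [K, §§1.3–1.5]. The boundary is *maximal*, that is, it is the Poisson boundary, if $\sigma(\xi)=\sigma(\zeta)$ modulo null sets.

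Let λ be the law of ξ. Given $\mathcal F_n$, the law of ξ is $x_n\lambda$. Hence $\lambda=\sum_g\mu^{*n}(g)\,g\lambda$ for every $n$, and so

$$g\lambda\le e^{\ell_\mu(g)}\lambda\qquad\text{whenever }\ell_\mu(g)<\infty. \tag{2.1}$$

**Theorem 2.1.** *Let μ be any probability measure on $G$, and let ξ be a μ-boundary. Suppose that for every $\varepsilon>0$ there are random sets $A_n\subset G$, measurable with respect to $\sigma(\xi)\vee\mathcal F_0$, such that*
$$\mathbf P\big(x_n\in A_n\text{ and }\#A_n\le e^{\varepsilon n}\text{ for infinitely many }n\big)>0 .$$
*Then ξ is maximal.*

For criteria of this kind with finite entropy, see [K, §4] and [LP]. The version in [FT] assumes finite conditional entropy. We use Kaimanovich's Radon–Nikodym cocycles, but subtract them before integrating.

*Proof.* Let ν be the law of ζ. For $g$ in the semigroup generated by $\operatorname{supp}\mu$, put $k_g=dg\lambda/d\lambda$ and $k'_g=dg\nu/d\nu$. The Markov property gives

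$$\mathbf P(h_1=g_1,\dots,h_n=g_n\mid\xi)=\mu(g_1)\cdots\mu(g_n)\,k_{g_1\cdots g_n}(\xi), \tag{2.2}$$

and likewise for ζ and $k'$. In particular, $k_{x_n}(\xi)$ and $k'_{x_n}(\zeta)$ are almost surely positive and finite. Put
$$c_n=\log\frac{k'_{x_n}(\zeta)}{k_{x_n}(\xi)}.$$
The chain rule $k_{gh}(b)=k_g(b)k_h(g^{-1}b)$ and its analogue for $k'$ give $c_n=\sum_{i=0}^{n-1}c_1\circ\theta^i$.

Since ξ is a function of ζ, conditioning on ζ gives
$$\mathbf E e^{-c_1}=\sum_g\mu(g)\,\mathbf E\big[k_g(\xi)\mathbf 1_{\{k'_g(\zeta)>0\}}\big]\le1.$$
So the negative part of $c_1$ is integrable, and $\Delta=\mathbf Ec_1$ lies in $[0,\infty]$ by Jensen's inequality. By Birkhoff's theorem, with truncation if $\Delta=\infty$, we have $c_n/n\to\Delta$ almost surely.

Put $p_n(g)=\mathbf P(x_n=g\mid\xi)=\mu^{*n}(g)k_g(\xi)$. Since $\mu^{*n}(g)k'_g(\zeta)$ is a conditional probability, it is at most 1. Therefore
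$$p_n(x_n)\le e^{-c_n}.$$

Suppose that $\Delta>0$, and choose $0<2\varepsilon<\Delta$. Almost surely $p_n(x_n)\le e^{-2\varepsilon n}$ for all large $n$. On the other hand, $\mathcal F_0$ is independent of $(x_n,\xi)$, so
$$\mathbf P\big(x_n\in A_n,\ \#A_n\le e^{\varepsilon n},\ p_n(x_n)\le e^{-2\varepsilon n}\big)\le e^{-\varepsilon n}.$$
The Borel–Cantelli lemma now contradicts the hypothesis. Hence $\Delta=0$.

The nonnegative variable $c_1+e^{-c_1}-1$ then has mean at most zero. So $c_1=0$, and hence $c_n=0$ for every $n$, almost surely. By (2.2), the conditional laws of $(h_1,\dots,h_n)$ given ζ and given ξ agree on the support of the former. Both are probability measures, so they are equal.

It follows that $\mathbf E[F\mid\zeta]=\mathbf E[F\mid\xi]$ for every bounded function $F$ of $(h_i)_{i\ge1}$. Taking $F$ to be a function of ζ proves maximality. ∎

## 3. Light tails

Put $\varphi_k=\varphi(2^{2^k})$ and $\omega_k=2^k\varphi_k$. On the block $2^{2^k}\le R<2^{2^{k+1}}$, the sum of $1/(R\log R)$ lies between two positive absolute constants, and
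$$\tfrac12\omega_{k+1}\le\varphi(R)\log_2R\le2\omega_k.$$
Therefore

$$\varphi\text{ is light}\iff\sum_ke^{-C\omega_k}=\infty\ \text{ for every }C>0. \tag{3.1}$$

In particular, φ is light if $\omega_k=o(\log k)$. It is not light if $\omega_k\ge c\log k$ eventually, for some $c>0$. A finite logarithmic moment gives $\omega_k\to0$. This proves the assertions following (1.1).

The next lemma is a variant of the classical series tests for the minimal growth of partial maxima; see [Kl].

**Lemma 3.1.** *Let $\ell:G\to[0,\infty]$ be subadditive, finite on $\operatorname{supp}\mu$, and have a light tail. Let $D$ be an event of positive probability, and let $\varepsilon>0$. With probability at least $1/2$, there are infinitely many $n$ such that $\theta^{-n}D$ occurs and $\ell(x_n)\le e^{\varepsilon n}$.*

*Proof.* Let $\varphi(R)=\mu\{\ell>R\}$, and consider only $k$ with $\varphi_k\le1/2$. Fix an integer $C>2/\varepsilon$. Put $n_k=C2^k$ and
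$$E_k=\{\ell(h_i)\le2^{2^k}\text{ for }1\le i\le n_k\},\qquad a_k=\mathbf P(E_k).$$
Then $a_k=(1-\varphi_k)^{n_k}\ge e^{-2C\omega_k}$, so $\sum a_k=\infty$.

For $k<l$, independence gives $\mathbf P(E_k\cap E_l)=a_ka_l^{1-\vartheta}$, where $\vartheta=2^{k-l}\le1/2$. If $a_l\ge2^{-1/\vartheta}$, then $a_l^{1-\vartheta}\le2a_l$. Otherwise $a_l^{1-\vartheta}\le a_l^{1/2}\le2^{-2^{l-k-1}}$. Since $\sum_{m\ge0}2^{-2^m}<1$, we obtain
$$\sum_{k,l\le N}\mathbf P(E_k\cap E_l)\le2\Big(\sum_{k\le N}a_k\Big)^2+3\sum_{k\le N}a_k.$$
The Kochen–Stone inequality [KS] gives
$$\mathbf P(E_k\text{ infinitely often})\ge\limsup_N\frac{(\sum_{k\le N}a_k)^2}{\sum_{k,l\le N}\mathbf P(E_k\cap E_l)}\ge\frac12 .$$

By Birkhoff's theorem, almost surely for all large $k$ there is $n\in[n_k/2,n_k]$ such that $\theta^{-n}D$ occurs. If $E_k$ occurs and $k$ is large, this $n$ satisfies $\ell(x_n)\le n2^{2^k}\le ne^{2n/C}\le e^{\varepsilon n}$. ∎

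## 4. Two strip criteria

Let $\xi\in B$ be a μ-boundary with law λ. Let $\xi_-\in B_-$ be a boundary for the reflected measure $\check\mu(g)=\mu(g^{-1})$, evaluated on the increments $h_0^{-1},h_{-1}^{-1},\dots$. Then $\xi_-$ is $\mathcal F_0$-measurable, and $(\xi_-,\xi)\circ\theta^n=x_n^{-1}(\xi_-,\xi)$.

Following [K], a *strip* is a measurable equivariant assignment $(b_-,b)\mapsto S(b_-,b)\subset G$. Write $S=S(\xi_-,\xi)$. We require $\mathbf P(e\in S)>0$. By equivariance,

$$\{x_n\in S\}=\theta^{-n}\{e\in S\}. \tag{4.1}$$

**Theorem 4.1.** *Let $|\cdot|:G\to[0,\infty)$ be subadditive with a light tail. Suppose that there is a strip for which $\#\{g\in S:|g|\le R\}$ almost surely grows at most polynomially in $R$. Then ξ is maximal.*

*Proof.* Choose $m$ such that, with probability greater than $1/2$, this cardinality is at most $R^m$ for all large $R$. Put $A_n=\{g\in S:|g|\le e^{\varepsilon n}\}$. By Lemma 3.1 and (4.1), with positive probability we have $x_n\in A_n$ and $\#A_n\le e^{m\varepsilon n}$ infinitely often. Apply Theorem 2.1. ∎

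If $S$ is only known to be nonempty with positive probability, a suitable right translate $Sg$ is a strip in our sense, and it still has polynomial growth.

Theorems 6.6, 9.2 and 10.7 of [K] concern general compactifications, rank one manifolds, and discrete subgroups of semisimple groups. Their proofs use the entropy and moment hypotheses only to apply the polynomial strip criterion. By Theorem 4.1, all three remain true when those two hypotheses are replaced by a light tail for the gauge.

The second criterion assumes nothing about the geometric size of the increments.

**Definition.** A *scale* on $(B,\lambda)$ is a pair $(d,s)$, where $d$ is a jointly measurable pseudometric on $B$ and $s:G\to\mathbb Z$, such that
$$\lim_{K\to\infty}\ \sup_{g\in G}\ (\lambda\otimes\lambda)\big\{(b,b'):\ |\log d(gb,gb')+s(g)|>K\big\}=0 .$$

Thus two independent points of law $g\lambda$ are typically at distance about $e^{-s(g)}$.

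**Lemma 4.2.** *Let $(d,s)$ be a scale, and let $0<\eta<1/2$. There are a constant $K$ and sets $I_T(b)\subset\mathbb Z$, defined for $T\ge1$ and depending measurably on $b\in B$, such that $\#I_T(b)\le8KT$ and*
$$g\lambda\{b:s(g)\in I_T(b)\}\ge1-2\eta\qquad\text{whenever }\ell_\mu(g)\le T.$$

*Proof.* Choose an integer $K\ge1$ such that, for all $g$,
$$(g\lambda\otimes g\lambda)\{|\log d(b,b')+s(g)|>K-1\}\le\eta^2.$$
Put $m_b(t)=\lambda\{b':d(b,b')\le e^{-t}\}$, which is non-increasing in $t$. Define
$$I_T(b)=\big\{t\in\mathbb Z:\ m_b(t-K)\ge\tfrac12e^{-T}\ \text{ and }\ m_b(t+K)\le\tfrac12m_b(t-K)\big\}.$$
If $t<t'$ belong to $I_T(b)$ and are congruent modulo $2K$, then $m_b(t'-K)\le\frac12m_b(t-K)$. Each residue class therefore contains at most $2+T/\log2\le4T$ elements. This gives the bound on $\#I_T(b)$.

Fix $g$ with $\ell_\mu(g)\le T$, and put $t=s(g)$. Call $b$ *typical* if
$$g\lambda\{b':|\log d(b,b')+t|>K-1\}\le\eta.$$
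By Markov's inequality, the atypical points have $g\lambda$-measure at most η. By (2.1), every typical $b$ satisfies $m_b(t-K)\ge\frac12e^{-T}$. Since $\eta<1/2$, any two typical points are within $e^{K-1-t}$ of a common point, and hence within $2e^{K-1-t}$ of each other.

Call a typical point $b$ *heavy* if $m_b(t+K)>\frac12m_b(t-K)$. It remains to show that the heavy points have $g\lambda$-measure at most η.

Suppose that $b,b'$ are heavy and $d(b,b')>2e^{-t-K}$. We may assume $m_b(t+K)\le m_{b'}(t+K)$. The closed balls of radius $e^{-t-K}$ about $b$ and $b'$ are disjoint. Both lie in the ball of radius $e^{K-t}$ about $b$, because $2e^{K-1}+e^{-K}\le e^K$. So $m_b(t-K)\ge2m_b(t+K)$, a contradiction.

Hence, if there is a heavy point $b_0$, all heavy points lie within $2e^{-t-K}<e^{-t-(K-1)}$ of it. Since $b_0$ is typical, they have $g\lambda$-measure at most η. ∎

**Theorem 4.3.** *Suppose that there are scales $(d_1,s_1),\dots,(d_r,s_r)$ on $(B,\lambda)$ and a strip $S$ such that, almost surely,*

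$$N_S:=\sup_{a\in\mathbb Z^r}\#\{g\in S:(s_1(g),\dots,s_r(g))=a\}<\infty. \tag{4.2}$$

*If $\ell_\mu$ has a light tail, then ξ is maximal.*

*Proof.* Choose $c\in(0,1)$ such that $D=\{\mathbf P(e\in S\mid\mathcal F_0)>c\}$ has positive probability. Apply Lemma 4.2 to each scale with $\eta=c/(4r)$, obtaining sets $I_T^j(b)$. Given $\varepsilon>0$, put $T_n=e^{\varepsilon n}$ and
$$A_n=\{g\in S:\ s_j(g)\in I^j_{T_n}(\xi)\text{ for }j=1,\dots,r\}.$$
Then $\#A_n=O(N_ST_n^r)$. So almost surely $\#A_n\le e^{(r+1)\varepsilon n}$ for all large $n$.

The event $D_n=\theta^{-n}D\cap\{\ell_\mu(x_n)\le T_n\}$ belongs to $\mathcal F_n$. Given $\mathcal F_n$, the law of ξ is $x_n\lambda$. By (4.1) and Lemma 4.2, on $D_n$ we have
$$\mathbf P(x_n\in A_n\mid\mathcal F_n)\ge c-2r\eta=c/2.$$

Fix $m$. By Lemma 3.1, with probability at least $1/2$ some $D_n$ with $n\ge m$ occurs. Decomposing according to the first such $n$ gives
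$$\mathbf P(x_n\in A_n\text{ for some }n\ge m)\ge c/4.$$
Letting $m\to\infty$, we see that $x_n\in A_n$ infinitely often with probability at least $c/4$. Apply Theorem 2.1. ∎

## 5. Proof of Theorem A

In each setting we construct scales and a strip satisfying (4.2), with $0\le s_j(g)\le C|g|$. This suffices. If $\log(1/\mu(g))$ or $\ell_\mu$ has a light tail, Theorem 4.3 applies. The bound on $s_j$ and (4.2) give $\#\{g\in S:|g|\le R\}=O(R^r)$, so Theorem 4.1 applies if $|g|$ has a light tail.

In (a), (b) and (c), the forward and backward walks converge to the boundary, and their limit laws λ and $\lambda_-$ are non-atomic. See [K, Theorems 2.4, 7.6, 8.3] and [MT1, Theorem 1.1].

### Settings (a) and (b)

In (a), let $X$ be the Cayley graph and $o=e$. Let δ be a hyperbolicity constant, and write $(\cdot|\cdot)_p$ for the Gromov product at $p$.

*The scale.* Take a visual metric $d_1$ on $\partial X$, so that $\log d_1(b,b')=-a(b|b')_o+O(1)$ for some $a>0$. Put $s_1(g)=\lfloor a|g|\rfloor$. The definition of the Gromov product gives
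$$(gb|gb')_o=|g|+(b|b')_o-(g^{-1}o|b)_o-(g^{-1}o|b')_o+O(\delta).$$
Since λ is non-atomic, $(b|b')_o$ is finite for $\lambda\otimes\lambda$-almost every pair. Hyperbolicity gives
$$\sup_{p\in X}\lambda\{b:(p|b)_o>K\}^2\le(\lambda\otimes\lambda)\{(b|b')_o>K-O(\delta)\},$$
and the right side tends to zero as $K\to\infty$. So $(d_1,s_1)$ is a scale.

*The strip.* We use a form of the strips of [MT1, MT2]. For $K>0$ and $v\in G$, put
$$S(b_-,b)=\{g:\ (b_-|b)_{go}\le K\ \text{ and }\ (b_-|b)_{gvo}\le K\}.$$
For $b_-\ne b$, choose a $(1,O(\delta))$-quasigeodesic α joining them. For each $g\in S(b_-,b)$ there are integers $t,t'$ such that $go$ and $gvo$ lie within $K'$ of $\alpha(t)$ and $\alpha(t')$ respectively. Here $K'$ depends only on $K$ and δ. If $g_1,g_2$ have the same pair $(t,t')$, then $g_1^{-1}g_2$ belongs to
$$F=\{u\in G:\ d(o,uo)\le2K',\ d(vo,uvo)\le2K'\}.$$
Moreover,
$$\big||t|-|g|\big|\le d(o,\alpha(0))+K'+O(\delta),\qquad|t-t'|\le|v|+2K'+O(\delta).$$
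So each value of $s_1(g)$ allows a bounded number of pairs $(t,t')$. Thus (4.2) holds whenever $F$ is finite.

In (a), take $v=e$. Then $F$ is finite. Since $\xi_-\ne\xi$ almost surely, $\mathbf P(e\in S)>0$ for large $K$.

In (b), let $f^\pm$ be the fixed points of $f$. The product $(f^-|f^+)_{f^No}$ does not depend on $N$. We can therefore fix $K$ such that, for each choice $v=f^N$, we have $e\in S(b_-,b)$ on some neighbourhood of $(f^-,f^+)$. Now use WPD to choose $N$ so that $F$ is finite.

We have $f^k\lambda\ll\lambda$ by (2.1), and $f^k\lambda\to\delta_{f^+}$ by non-atomicity. So $f^+\in\operatorname{supp}\lambda$. Likewise $f^-\in\operatorname{supp}\lambda_-$. Independence of $\xi_-$ and ξ gives $\mathbf P(e\in S)>0$.

### Setting (c)

Let $B_R$ be the ball of radius $R$ about $e$ in the Cayley graph. For distinct ends $b,b'$, let $\langle b,b'\rangle$ be the least integer $R\ge0$ such that $B_R$ separates them. Then $d_1=e^{-\langle\cdot,\cdot\rangle}$ is an ultrametric. Put $s_1(g)=|g|$.

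Since $gB_R\subset B_{|g|+R}$, we have $\langle gb,gb'\rangle\le|g|+\langle b,b'\rangle$.

For the lower bound, let $K$ be an integer with $0\le K<|g|$. The ball $g^{-1}B_{|g|-K-1}$ is connected and misses $B_K$, so it lies in one component $W$ of $G\setminus B_K$. The complement of $W$ is connected. Hence, if neither $b$ nor $b'$ is an end of $W$, this ball does not separate them, and $\langle gb,gb'\rangle\ge|g|-K$. This inequality is trivial when $|g|\le K$. Finally,
$$\lambda(\text{ends of }W)^2\le(\lambda\otimes\lambda)\{\langle b,b'\rangle>K\},$$
which tends to zero as $K\to\infty$. So $(d_1,s_1)$ is a scale.

Put $S(b_-,b)=\{g:gB_K\text{ separates }b_-\text{ from }b\}$, with $K$ so large that $\mathbf P(e\in S)>0$. This set lies in the $K$-neighbourhood of any bi-infinite geodesic from $b_-$ to $b$. It therefore meets the spheres about $e$ in a bounded number of points, which is (4.2).

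### Setting (d)

Let κ be the Cartan projection, so that $|g|=\|\kappa(g)\|$. Let $\alpha_1,\dots,\alpha_r$ be the simple restricted roots. We use the following standard facts.

1. Almost surely $\xi_-$ and ξ are opposite. Opposite pairs determine maximal flats equivariantly. See [GR] and [K, §§10.5–10.7].
2. For each $j$ there are an irreducible representation of the ambient group on a Euclidean space $V_j$ and a continuous equivariant map $B\to\mathbb P(V_j)$. The two largest singular values of $g$ on $V_j$ satisfy $\sigma_1/\sigma_2=e^{\alpha_j(\kappa(g))}$. See [BQ, Chapter 6].
3. The image of λ in $\mathbb P(V_j)$ gives zero mass to every hyperplane, because it is stationary for a strongly irreducible semigroup. See [BQ, Chapter 4].
4. $\|\kappa(g)-\kappa(g')\|\le\operatorname{dist}(go,g'o)$.

*The scales.* Represent the images of $b,b'$ in $\mathbb P(V_j)$ by unit vectors $v,v'$. Put
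$$d_j(b,b')=\|v\wedge v'\|,\qquad s_j(g)=\lfloor\alpha_j(\kappa(g))\rfloor.$$
Then
$$e^{\alpha_j(\kappa(g))}d_j(gb,gb')=\frac{\|gv\wedge gv'\|}{\sigma_1\sigma_2}\cdot\frac{\sigma_1}{\|gv\|}\cdot\frac{\sigma_1}{\|gv'\|}.$$
Let $e_1,e_2$ be orthonormal right singular vectors for $\sigma_1,\sigma_2$. The displayed quantity lies between
$$|\langle v\wedge v',e_1\wedge e_2\rangle|\qquad\text{and}\qquad|\langle v,e_1\rangle\langle v',e_1\rangle|^{-1}.$$

For any fixed orthonormal pair $(e_1,e_2)$, these three inner products are almost surely nonzero by fact 3. For the first of them, note that it is a nonzero linear form in $v'$ once $\langle v,e_1\rangle\ne0$.

The probability that one of them has absolute value at most $u$ tends to zero with $u$, uniformly in $(e_1,e_2)$. Otherwise a convergent sequence of orthonormal pairs would give a limiting pair for which one of them vanishes with positive probability. So $(d_j,s_j)$ is a scale.

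*The strip.* Let $S$ consist of the $g\in G$ such that $go$ is within $K$ of the flat determined by $(\xi_-,\xi)$. For large $K$ we have $\mathbf P(e\in S)>0$.

Write the flat as $u\exp(\mathfrak a)o$. If $go$ is within $K$ of $u\exp(H)o$, then by fact 4, $\kappa(g)$ is within $K+\operatorname{dist}(o,uo)$ of a Weyl conjugate of $H$. The simple roots form a basis of $\mathfrak a^*$. So prescribing all the $s_j(g)$ confines $go$ to a bounded number of balls of bounded radius. By discreteness, a ball of given radius contains $go$ for a bounded number of $g\in G$, uniformly in its centre. This proves (4.2) and completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

As in [CF], we observe a simple random walk at randomized stopping times, which leaves the limit point unchanged. The idea of recovering the past from record increments comes from [FHTV, EK].

To control the tail, we use a random table. Each step reads a short piece of the trajectory and looks up how much farther to travel. We show that the limit point and any later position then usually determine a coin tossed at the first step. That coin is independent of the limit point.

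### 6.1. Simple random walk

Fix a symmetric generating set with $q-1$ elements, so that balls satisfy $\#B_u\le q^u$. Let $(X_t)$ be simple random walk and ξ its limit. Let $Y_r$ be the first point of the walk at distance $r$ from $e$. Choose geodesic rays $\gamma_b$ from $e$ to $b\in\partial G$, measurably in $b$, and put $\gamma=\gamma_\xi$.

We use three standard facts.

**(F1)** There is an integer $c\ge0$ such that geodesic rays $\alpha,\beta$ with the same endpoint satisfy $d(\alpha(r),\beta(r))\le d(\alpha(0),\beta(0))+c$ for all $r\ge0$. This follows from the tripod approximation of triangles [GH].

**(F2)** There is $\rho<1$ with $\mathbf P(X_t=g)\le\rho^t$ for all $t$ and $g$. This is Kesten's theorem, since $G$ is non-amenable.

**(F3)** There is $C$ such that $\mathbf P((g|\xi)_e>u)\le Ce^{-u/C}$ for all $g$ and $u$. Indeed, by the shadow lemma for harmonic measure [BHM], the shadow of a point $x$ has measure at most a constant times the probability of visiting $x$. By (F2), that probability is at most $\rho^{|x|}/(1-\rho)$.

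We have $d(Y_r,\gamma(r))\le2(Y_r^{-1}|Y_r^{-1}\xi)_e+O(1)$. By the strong Markov property, $Y_r^{-1}\xi$ is independent of $Y_r$ and has the law of ξ. So (F3) gives a constant $C'$ such that

$$\mathbf P\big(d(Y_r,\gamma(r))>u\big)\le C'e^{-u/C'}\qquad\text{for all }r,u. \tag{6.1}$$

For positive integers $A,M$ and an integer $s\ge0$, put
$$W_M(s)=B_M\,\gamma(s)^{-1}\gamma(s+AM)\,B_M.$$
Say that ξ is *$M$-nonrepeating* if $W_M(s)\cap W_M(s')=\varnothing$ whenever $s+AM\le s'\le4^M-AM$.

**Lemma 6.1.** *For a sufficiently large $A$, the point ξ fails to be $M$-nonrepeating with probability $O(2^{-M})$.*

*Proof.* By (6.1), there is an integer $C_1$, independent of $A$, such that $d(Y_r,\gamma(r))\le C_1M$ for all $r\le4^M$, outside an event of probability $O(2^{-M})$. When these bounds hold, an intersection of $W_M(s)$ and $W_M(s')$ implies
$$Y_{s'}^{-1}Y_{s'+AM}\in B_{C_2M}\,Y_s^{-1}Y_{s+AM}\,B_{C_2M},\qquad C_2=2C_1+2.$$

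The set on the right is known when the walk first reaches distance $s'$, and it has at most $q^{2C_2M}$ elements. The walk needs at least $AM$ further steps to reach distance $s'+AM$. So by (F2), the left side takes any prescribed value with conditional probability at most $\rho^{AM}/(1-\rho)$.

Summing over $s,s'$ gives the bound $16^Mq^{2C_2M}\rho^{AM}/(1-\rho)$. This is $O(2^{-M})$ for large $A$. ∎

### 6.2. The construction

Fix $A$ as in Lemma 6.1. Since φ is not light, (3.1) gives $C_0\ge1$ with $\sum_ke^{-C_0\omega_k}<\infty$. Choose $0<\varepsilon\le1/16$ with $(q+1)^\varepsilon\le2^{1/16}$, and put
$$K=10\Big(2c+6+2\sup_r\mathbf E\,d(Y_r,\gamma(r))\Big),\qquad D=16C_0K/\varepsilon.$$

The last parameter is a large integer $k_0$. The numbers $2^k$ with $k\ge k_0$ are called *levels*. We take $k_0$ large enough that every level $M$ satisfies

$$M(AM+2^{M+1})\le4^M,\qquad M(AM+2^{M/2+1})\le2^{3M/4}<2^{M-1},\qquad AM2^{M/8}\le2^{3M/4}. \tag{6.2}$$

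Take the following random variables, independent of each other and of $(X_t)$.

- A *table* $U$. For each level $L$ and each $w\in G$, the entry $U(L,w)$ is uniform on the integers in $[2^L,2^{L+1})$. All entries are independent.
- Nonnegative integers $J_1,J_2,\dots$ with $\mathbf P(J_i=0)=1/2$ and
$$\mathbf P(J_i\ge j)=\min\{(2/3)^j,\ D\varphi_{k_0+j+3}\}\qquad(j\ge2).$$
- Nonnegative integers $N_1,N_2,\dots$ with $\mathbf P(N_i=n)=2^{-n-1}$.

Thus $\mathbf EJ_i\le2$ and $\mathbf EN_i=1$. Put $L_i=2^{k_0+J_i}$.

Starting from $x_0=e$, divide the simple random walk into rounds. Round $i$ starts at $x_{i-1}$ and has three stages.

1. Run until the walk is at distance $AL_i$ from $x_{i-1}$. Call the position $z_i$, and put $w_i=x_{i-1}^{-1}z_i$.
2. Continue until the walk is at distance $U(L_i,w_i)$ from $z_i$.
3. Take $N_i$ more steps, and call the position $x_i$.

For a fixed table $U$, the rounds, translated to start at $e$, are independent and identically distributed. So $(x_n)$ is a random walk, with a step law $\mu_U$. Stage 3 gives $\mu_U$ full support. The limit of $(x_n)$ is ξ, which is independent of $(U,J_1)$.

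### 6.3. Codes

For $x\in G$, let $\gamma^x=x\gamma_{x^{-1}\xi}$, a geodesic ray from $x$ to ξ.

A *code* is a finite, possibly empty, sequence $P=(j_i,t_i,t_i')_{i=1}^n$, with integers $j_i\ge0$ and $t_i,t_i'\in G$. Its $i$-th step has level $l_i=2^{k_0+j_i}$ and cost
$$\operatorname{cost}_i=2c+3+j_i+|t_i|+|t_i'|.$$
Given $(\xi,U)$, a code determines points $y_i\in G$ and integer *positions* $s_i$. Start with $y_0=e$ and $s_0=0$, and put
$$\hat z_i=\gamma^{y_{i-1}}(Al_i)\,t_i,\qquad\hat w_i=y_{i-1}^{-1}\hat z_i,$$
$$y_i=\gamma^{\hat z_i}\big(U(l_i,\hat w_i)\big)\,t_i',\qquad s_i=s_{i-1}+Al_i+U(l_i,\hat w_i).$$
We call $y_n$ the *endpoint* of $P$, and write $s(P)=s_n$. The code is *admissible* if

$$\sum_{i\le m}\operatorname{cost}_i\ \le\ Km\ \le\ \varepsilon\max_{i\le m}l_i\qquad(1\le m\le n). \tag{6.3}$$

Admissibility does not depend on $(\xi,U)$, and it passes to initial segments.

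A code can be written as a word in $q$ letters, of length at most its total cost. To do so, write each $j_i$ in unary, write $t_i,t_i'$ as shortest words, and use one extra letter as a separator. Hence

$$\#\{\text{admissible codes with largest level }M\}\le(q+1)^{\varepsilon M}\le2^{M/16}. \tag{6.4}$$

Such a code has at most $M$ steps, so $s_n\le4^M$ by (6.2). Apply (F1) twice at each step, comparing with subrays of γ. The accumulated error is at most the total cost, so

$$d(y_i,\gamma(s_i))\le M,\qquad d\big(\hat z_i,\gamma(s_{i-1}+Al_i)\big)\le M. \tag{6.5}$$

In particular,

$$\hat w_i\in W_M(s_{i-1})\qquad\text{whenever }l_i=M. \tag{6.6}$$

The actual walk has an infinite *true code*. It is obtained by taking $j_i=J_i$ and choosing $t_i,t_i'$ so that $\hat z_i=z_i$ and $y_i=x_i$.

**Lemma 6.2.** *For large $k_0$, with probability at least $7/8$ every finite initial segment of the true code is admissible.*

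*Proof.* Fix $U$. The $i$-th true cost is a fixed function of the rounds $i,i+1,\dots$, so the true costs form a stationary sequence. By the strong Markov property at the start of stage 2 and the choice of $K$, their mean is at most $K/10$. By the maximal ergodic inequality, the first inequality in (6.3) fails for some $m$ with probability at most $1/10$.

Suppose that the second inequality fails at $m$, with $\max_{i\le m}L_i=2^k$. Then the first $\lceil\varepsilon2^k/K\rceil$ levels are all at most $2^k$. For every $k\ge k_0$,
$$\mathbf P(L_1>2^k)\ge\min\{\tfrac12(2/3)^{k-k_0},\ D\varphi_{k+4}\}.$$
So the probability of such a failure is at most
$$\sum_{j\ge0}\exp\Big(-\frac{\varepsilon2^{k_0}}{2K}(4/3)^j\Big)+\sum_{k\ge k_0}e^{-C_0\omega_{k+4}}.$$
Both sums tend to zero as $k_0\to\infty$. ∎

### 6.4. Decoding the first step

Call $(\xi,U)$ *separating* if the following holds for every level $M$. Let $P,P'$ be any admissible codes, of lengths $n,n'$, each having largest level $M$ and last step of level $M$. Then their positions satisfy

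$$|s_{n-1}-s'_{n'-1}|\ge AM\quad\Longrightarrow\quad|s_n-s'_{n'}|>2\cdot2^{3M/4}. \tag{6.7}$$

**Lemma 6.3.** *For large $k_0$, the pair $(\xi,U)$ is separating with probability at least $7/8$.*

*Proof.* Fix a level $M$, an $M$-nonrepeating ξ, and an ordered pair $P,P'$ as above. Compute all the steps of $P'$ and the first $n-1$ steps of $P$, revealing only the table entries that are consulted. This determines $s'_{n'-1}$, $s'_{n'}$, $s_{n-1}$ and $\hat w_n$.

Suppose that $s_{n-1}\ge s'_{n'-1}+AM$. Every step of level $M$ computed so far, in either code, starts at a position at most $s_{n-1}-AM$. By (6.6) and nonrepetition, none of these steps consulted the entry $(M,\hat w_n)$. That entry is therefore conditionally uniform on $2^M$ values. So the conditional probability that $|s_n-s'_{n'}|\le2\cdot2^{3M/4}$ is at most $5\cdot2^{-M/4}$.

By (6.4), there are at most $2^{M/8}$ ordered pairs. Together with Lemma 6.1, this bounds the probability of failure at level $M$ by $5\cdot2^{-M/8}+O(2^{-M})$. The sum over all levels tends to zero as $k_0\to\infty$. ∎

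**Lemma 6.4.** *If $(\xi,U)$ is separating, any two nonempty admissible codes with the same endpoint have the same first level.*

*Proof.* We prove the following claim by induction on the sum of the lengths.

> Let $P,P'$ be admissible codes, not both empty, and let $M$ be the largest level in either. If $|s(P)-s(P')|\le2^{3M/4}$, then both are nonempty and they have the same first level.

The claim implies the lemma. Indeed, by (6.5) and (6.2), equal endpoints give $|s(P)-s(P')|\le2M\le2^{3M/4}$.

Levels below $M$ are at most $M/2$. By (6.2), the steps of these levels contribute at most $2^{3M/4}$ in total to each of $s(P)$ and $s(P')$. A step of level $M$ contributes at least $2^M>2\cdot2^{3M/4}$. So both codes contain a step of level $M$.

Let $i$ and $i'$ be the last such steps. Then $|s_i-s'_{i'}|\le2\cdot2^{3M/4}$. Applying (6.7) to the initial segments of lengths $i$ and $i'$ gives
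$$|s_{i-1}-s'_{i'-1}|<AM.$$

If $i=i'=1$, both first levels equal $M$ and we are done. Otherwise, assume by symmetry that $i\ge2$. Let $M'$ be the largest level in the two initial segments of lengths $i-1$ and $i'-1$. By (6.3),
$$j_i\le Ki\le2K(i-1)\le2\varepsilon M'\le M'/8.$$
Since $2^{k_0}\le M'$, it follows from (6.2) that
$$AM=A\,2^{k_0+j_i}\le AM'2^{M'/8}\le2^{3M'/4}.$$
The induction hypothesis applies to these two initial segments, and the claim follows. ∎

### 6.5. The Gromov boundary is not maximal

Fix a large $k_0$. By Lemmas 6.2 and 6.3 and Fubini's theorem, we can fix a table $U$ with the following property. With probability at least $3/4$, the pair $(\xi,U)$ is separating and all finite initial segments of the true code are admissible.

Let $V(\xi)\subset G$ be the set of endpoints of nonempty admissible codes with $j_1=0$. There are countably many codes, so $V(\xi)$ depends measurably on ξ. Put
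$$Z=\{x_n\in V(\xi)\text{ for all large }n\}.$$
Since $\xi=\lim x_n$, this is a shift-invariant event of the path $(x_n)$. It is therefore measurable with respect to the Poisson boundary of $\mu_U$. By Lemma 6.4,

$$\mathbf P\big(\mathbf 1_Z=\mathbf 1_{\{J_1=0\}}\big)\ge3/4. \tag{6.8}$$

If ξ were maximal, $Z$ would agree almost surely with an event determined by ξ. It would then be independent of $J_1$, and the probability in (6.8) would equal $1/2$. So $\partial G$ is not the Poisson boundary of $\mu_U$.

### 6.6. The tail

Let $R$ be large, and choose $k$ with $2^{2^{k+2}}\le R<2^{2^{k+3}}$. By (6.2), $|x_1|\le4^{L_1}+N_1$. If $L_1\le2^k$, then $4^{L_1}\le\sqrt R$. Hence
$$\mu_U\{|g|>2\sqrt R\}\le D\varphi_{k+3}+2^{-\sqrt R}\le D\varphi(R)+2^{-\sqrt R}.$$

Put
$$\mu=\Big(1-\frac1{2D}\Big)\delta_e+\frac1{2D}\mu_U.$$
The μ-walk is the $\mu_U$-walk with independent holding times inserted. This changes neither ξ nor $Z$. So μ is fully supported, and $\partial G$ is not its Poisson boundary.

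Splitting according to whether $|g|>2\sqrt R$, we obtain
$$\mu\{g:\ |g|>R\text{ or }\mu(g)<e^{-R}\}\le\tfrac12\varphi(R)+2^{-\sqrt R}+q^{2\sqrt R}e^{-R}.$$
Since $\sum e^{-C_0\omega_k}<\infty$, we have $\omega_k\to\infty$, and hence $\varphi(R)\log R\to\infty$. So the right side is at most $\varphi(R)$ for all large $R$. This proves Theorem B. ∎
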